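\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, enumitem, hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\les}{\lesssim}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\mo}{\mathsf{j}}
\newcommand{\tail}{\mathsf{a}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\med}{median}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Elastic kink collisions determine the sine-Gordon potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

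\begin{abstract}
We prove that sine-Gordon is the only scalar field equation on the line, with a smooth potential and nondegenerate vacua, whose kinks collide elastically at speeds arbitrarily close to that of light. If the masses of neighbouring vacua differ by at most a factor of two, any infinite set of elastic speeds suffices. We also show that kink collisions in the $\phi^6$ model are inelastic at every positive speed.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the scalar field equation
\begin{equation} \label{eq}
(\partial_{tt} - \partial_{xx})\phi + V'(\phi) = 0, \qquad (t,x) \in \R \times \R.
\end{equation}
When $V(\phi) = 1-\cos\phi$, two colliding kinks emerge with their shapes and velocities intact. We show that this behaviour \emph{determines} the potential. Our motivation is the folklore conjecture, recorded by Jendrej, Kowalczyk, and Lawrie \cite{JKL}, that collisions are inelastic for all nonintegrable equations of the form \eqref{eq}. Our strategy comes from inverse scattering, namely from the deconvolution method of Hu, Killip, and Vi\c{s}an \cite{HKV} and of Killip, Murphy, and Vi\c{s}an \cite{KMV}.

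We assume no analyticity, symmetry, or periodicity of the potential.

\begin{definition}[Admissible potential]
A smooth function $V : \R \to [0,\infty)$ is \emph{admissible} if $V''(\omega) > 0$ whenever $V(\omega) = 0$. Such an $\omega$ is a \emph{vacuum}, and $m_\omega = \sqrt{V''(\omega)}$ is its \emph{mass}. A \emph{kink} is a nonconstant solution of $K'' = V'(K)$ that converges to vacua at $\pm\infty$.
\end{definition}

A kink obeys $K' = \pm\sqrt{2V(K)}$, so it is monotone and joins two adjacent vacua. We allow both signs; thus antikinks count as kinks. Given $v \in (0,1)$, we write
\[
\gamma = (1-v^2)^{-1/2}, \qquad p = \gamma(x-vt), \qquad q = \gamma(x+vt).
\]

\begin{definition}[Elastic collision] \label{D:elastic}
A global strong finite-energy solution $\phi$ of \eqref{eq} is an \emph{elastic collision with speed $v$} if
\[
\bigl\| (\phi - \Phi^\pm, \partial_t\phi - \partial_t\Phi^\pm)(t) \bigr\|_{H^1 \times L^2} \to 0 \quad \text{as $t \to \pm\infty$},
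\]
where
\[
\Phi^- = A(p) + B(q) - \omega_-, \qquad \Phi^+ = \tilde A(p) + \tilde B(q) - \omega_+
\]
for some kinks with $A(+\infty) = B(-\infty) = \omega_-$ and $\tilde B(+\infty) = \tilde A(-\infty) = \omega_+$.
\end{definition}

The outgoing kinks may be shifted and may even differ in kind from the incoming ones. No rate of convergence is required. Necessarily $A$ and $\tilde B$ have the same limit $\omega_L$ at $-\infty$, while $B$ and $\tilde A$ have the same limit $\omega_R$ at $+\infty$. We call $(\omega_L, \omega_-, \omega_R)$ the \emph{type} of the collision. To each type we attach the number
\[
\Lambda = \max\bigl\{ m_\omega / m_{\omega'} : \omega \in \{\omega_L, \omega_R\} \text{ and $\omega'$ is a vacuum adjacent to $\omega$} \bigr\}
\]
and a central vacuum: $\omega_* = \omega_-$ if $\omega_L \neq \omega_R$, and $\omega_* = \omega_R$ otherwise.

\begin{theorem}[Rigidity] \label{T:main}
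Let $V$ be admissible, and let $\omega_L$ and $\omega_R$ be vacua, possibly equal, adjacent to a vacuum $\omega_-$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Elastic collisions of type $(\omega_L,\omega_-,\omega_R)$ exist for infinitely many speeds with $2\gamma > \Lambda$.
\item Elastic collisions of this type exist for every speed $v \in (0,1)$.
\item There are $m, \nu > 0$ such that
\[
V(\phi) = \frac{m^2}{\nu^2}\bigl[1 - \cos\bigl(\nu(\phi - \omega_*)\bigr)\bigr] \quad \text{whenever } |\phi - \omega_*| \leq \frac{2\pi}{\nu}.
\]
\end{enumerate}
\end{theorem}

The content of the theorem is that (i) implies (iii). That (iii) implies (ii) follows by rescaling the Perring--Skyrme solutions \cite{PS}
\[
\pm 4\arctan\frac{v\sinh\gamma x}{\cosh\gamma vt} \qquad\text{and}\qquad \pm 4\arctan\frac{\sinh\gamma vt}{v\cosh\gamma x}.
\]
These take values in $(-2\pi,2\pi)$, so nothing can be said about $V$ outside the interval in (iii).

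Thus for every other potential, all sufficiently fast collisions are inelastic. The condition $2\gamma > \Lambda$ is vacuous when $\Lambda \leq 2$, for instance when all vacua have the same mass. In that case only finitely many speeds can be elastic. Sometimes there are none.

\begin{theorem}[Unequal masses] \label{T:mass}
In an elastic collision with $2\gamma > \Lambda$, the vacua $\omega_L$, $\omega_R$, $\omega_-$, $\omega_+$ all have the same mass. In particular, the $\phi^6$ model $V(\phi) = \phi^2(1-\phi^2)^2$ has no elastic collision at any speed $v \in (0,1)$.
\end{theorem}

All $\phi^6$ kinks have the same rest energy. Conservation of energy and momentum therefore excludes a pure outgoing pair with other velocities as well.

These are nonexistence theorems for solutions that are pure two-kinks, with fixed shifts, in both time directions. They give no lower bound on the radiated energy. We do not treat the zero-speed pairs of \cite{JKL} or speeds with $2\gamma \leq \Lambda$, and we do not know whether exceptional speeds ever occur.

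Solutions with prescribed kinks in \emph{one} time direction were constructed for general potentials by Chen and Jendrej \cite{CJ}. For the $\phi^6$ model, Moutinho \cite{Mou} followed two slow kinks through their collision. He showed that the defect is $O(v^k)$ for every $k$ and left inelasticity as an open problem; Theorem~\ref{T:mass} resolves this in the sense of Definition~\ref{D:elastic}. Fast collisions in periodic potentials were studied formally by Amin, Lim, and Yang \cite{ALY}. The expansion justified in Section~\ref{S:conv} is theirs, although they used it to compute phase shifts.

For other equations, inelasticity was proved by Martel and Merle \cite{MM11, MM15, MM18}, and by Mu\~noz \cite{Mun} for generalized KdV solitons of very different sizes. Rigidity of sine-Gordon has been established for \emph{breathers}, within classes of analytic nonlinearities \cite{BMW, Den, Kic}. We know of no earlier characterization of it by kink collisions.

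We now describe the proof. In \cite{HKV, KMV}, the Born approximation about a concentrated solution converts scattering data into the convolution of the nonlinearity with the distribution function of that solution. Nonvanishing of a Fourier transform then identifies the nonlinearity. In our problem, Lorentz contraction supplies the concentration. Elasticity at speeds tending to $1$ forces $V'$ to be an eigenfunction of a convolution operator on the circle, whose kernel $1/\sqrt{2V}$ is the distribution of the values of a kink (Proposition~\ref{P:conv}).

This kernel depends on the unknown, and we can deconvolve only at high frequencies. That is enough to reduce an arbitrary smooth potential to a trigonometric polynomial. To finish, and to treat speeds that stay away from $1$, we study the exponential tails of the solution, an idea used for other purposes in \cite{Kic, MM15}.

Section~\ref{S:exp} shows that the convergence in Definition~\ref{D:elastic} is exponential. Section~\ref{S:tails} follows the tail of one kink through the other and proves Theorem~\ref{T:mass}. Section~\ref{S:conv} derives the convolution equation, and Section~\ref{S:deconv} proves Theorem~\ref{T:main}.

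\subsection{Notation}
We write $f \les g$ for $f \leq Cg$, and $f \approx g$ for $f \les g \les f$. The constant $\delta > 0$ may change from line to line. Except in Section~\ref{S:conv}, constants may depend on $v$. The masses of the four vacua are $m_L$, $m_R$, $m_\pm$, and we translate $\phi$ so that $\omega_- = 0$.

Define $\theta > 0$ by $c = \cosh\theta = 2\gamma^2 - 1$ and $s = \sinh\theta = 2\gamma^2 v$. In the variables $(p,q)$, equation \eqref{eq} reads
\[
Q(\partial)\phi = V'(\phi), \qquad Q(\alpha,\beta) = \alpha^2 + 2c\alpha\beta + \beta^2.
\]
Time reversal $(p,q) \mapsto (q,p)$ and reflection $(p,q) \mapsto (-q,-p)$ both preserve the class of elastic collisions.

For $\xi = (a,b)$, let $\X(\xi)$ consist of the smooth functions on $\R^2$ that are $O(e^{-ap-bq})$ together with all their derivatives. For fixed $f$, the set of $\xi$ with $f \in \X(\xi)$ is convex. We write $\bO(f)$ for the product of $f$ with an element of $\X(0,0)$.

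Integrating $K' = \pm\sqrt{2V(K)}$ shows that near either end, a kink is a smooth function of $e^{-m|y|}$, where $m$ is the mass at that end. We define $\tail(K) \neq 0$ by
\[
K(y) = K(+\infty) + \tail(K)e^{-my} + O(e^{-2my}) \quad\text{as } y \to +\infty.
\]
Since $K'$ has no zeros, $L_K = -\partial^2 + V''(K)$ is nonnegative, and $0$ is a simple isolated eigenvalue with eigenfunction $K'$.

\section{Convergence to the asymptotic kinks} \label{S:exp}

Our first task is to obtain a rate of convergence. The functional $\mathcal F$ below is of the kind used in \cite{MM16, CJ}. For a result of this type for Klein--Gordon solitons in three dimensions, see \cite{CJ2}.

\begin{proposition}[Exponential convergence] \label{P:exp}
Every elastic collision is smooth. For some $\delta > 0$, the function $\phi - \Phi^\pm$ and all its derivatives are $O(e^{-\delta(|p|+|q|)})$ on $\{\pm t \geq 0\}$.
\end{proposition}

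\begin{proof}
Consider large positive $t$. Set $K_+ = \tilde A$, $K_- = \tilde B$, and $M = \|K_+'\|_2^2 + \|K_-'\|_2^2$. Let
\[
\Phi_y = K_+(p - y_+) + K_-(q - y_-) - \omega_+, \qquad g = (\phi - \Phi_y,\ \partial_t\phi - \partial_t\Phi_y),
\]
where $y$ is frozen when differentiating. The implicit function theorem gives $y(t) \to 0$ for which $\phi - \Phi_y$ is orthogonal to $K_+'(p-y_+)$ and $K_-'(q-y_-)$. Differentiating these conditions yields $|y'| \les \|g\|$, where the norm is that of $H^1 \times L^2$.

The densities $\en = \frac12\phi_t^2 + \frac12\phi_x^2 + V$ and $\mo = -\phi_t\phi_x$ satisfy
\[
\partial_t\en + \partial_x\mo = 0, \qquad \partial_t\mo + \partial_x(\en - 2V) = 0, \qquad \int \en\,dx = \gamma M.
\]
Let $\rho(t)$ be either $\sqrt t$ or $vt/2$. Put $N_\pm = \{|x \mp vt| < \rho\}$, $N = N_+ \cup N_-$, and
\[
\mathcal N = \sum_\pm \int_{N_\pm} (\en \mp v\mo)\,dx - \frac M\gamma, \qquad \mathcal E = \int_{N^c} \en\,dx.
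\]
Up to additive errors $O(e^{-\delta\rho})$, we have
\begin{equation} \label{coercive}
\mathcal N \approx \|g\|_{H^1\times L^2(N)}^2 \qquad\text{and}\qquad \mathcal E \approx \|g\|_{H^1\times L^2(N^c)}^2.
\end{equation}
The second relation holds because the vacua are nondegenerate. For the first, expand
\[
\en \mp v\mo = \tfrac12(\phi_t \pm v\phi_x)^2 + \tfrac1{2\gamma^2}\phi_x^2 + V(\phi)
\]
about the moving kink. The linear terms are exponentially small, and the cubic terms are negligible. The quadratic form is coercive by the spectral gap of $L_{K_\pm}$ and a partition of unity, since $V''(K_\pm)$ is bounded below by a positive constant away from the centre of $N_\pm$.

First take $\rho = \sqrt t$ and let $Y = \int \med\{-\rho, |x| - vt, \rho\}\,\en\,dx$. Then $|Y| \les 1 + \sqrt t\,\|g\|^2$. Differentiating $Y$ and adding $\gamma^{-2}(\int\en - \gamma M) = 0$, we obtain
\[
-vY' = \mathcal N + \bigl[\gamma^{-2} + O(t^{-1/2})\bigr]\mathcal E.
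\]
Hence $J(t) = \int_{t_0}^t \|g\|^2$ obeys $J \leq C + C\sqrt t\,J'$. If $J$ ever exceeded $2C$, it would grow faster than any power of $t$, which is impossible. So $J$ is bounded, and
\begin{equation} \label{liminf}
\liminf_{t\to\infty} t\|g(t)\|^2 = 0.
\end{equation}

For either choice of $\rho$, let $\ell = vt - \rho$, $\chi = v\med\{-1, x/\ell, 1\}$, and
\[
\mathcal F = \int (\en - \chi\mo)\,dx - \frac M\gamma = \mathcal N + \int_{N^c}(\en - \chi\mo)\,dx.
\]
By \eqref{coercive}, $\mathcal F \approx \|g\|^2$ up to $O(e^{-\delta\rho})$. As $V \geq 0$ and $|\chi\mo| \leq v\en$,
\[
\mathcal F' = -\frac v\ell \int_{|x|<\ell} \Bigl(\en - 2V - \frac{\ell'}{v}\chi\mo\Bigr)dx \geq -\frac v\ell(1 + C\rho')\bigl(\mathcal F + Ce^{-\delta\rho}\bigr).
\]
When $\rho = \sqrt t$, the coefficient is $t^{-1} + O(t^{-3/2})$, so the integrating factor is comparable to $t$. Integrating back from infinity and using \eqref{liminf}, we find $\|g\| \les e^{-\delta\sqrt t}$. When $\rho = vt/2$, the integrating factor is a power of $t$, and the same argument now gives $\|g\| \les e^{-\delta t}$. Then $|y| \les e^{-\delta t}$ too. By time reversal, the convergence in Definition~\ref{D:elastic} is exponential in both directions.

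Next let $x \geq 4|t|$ be large, and set $T = x/4$. The energy in $[x,\infty)$ at time $t$ is at most the energy in $[2T,\infty)$ at time $T$, which is $O(e^{-\delta T})$. This energy dominates $|\int_{\phi(t,x)}^{\omega_R}\sqrt{2V}|$, so $\phi(t,x) - \omega_R = O(e^{-\delta x})$. The region $x \leq -4|t|$ is similar. This proves the stated bound without derivatives.

Finally, join $\Phi^-$ to $\Phi^+$ by a smooth cutoff in $t$, and let $u$ be the difference between $\phi$ and the resulting function. In null coordinates $(a,b)$ we have $u_{ab} = G$, where $G$ decays exponentially with $k$ derivatives whenever $u$ does. Since $u$ vanishes at infinity, $u_a = -\int_b^{\pm\infty} G\,db'$ for both signs, and likewise for $u_b$. Choosing the sign to be that of $b$ (respectively $a$) gains one derivative without loss of decay. Induction completes the proof.
\end{proof}

\section{The tails of an elastic collision} \label{S:tails}

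Long before the collision, the tail of $A$ passes through $B$. We will compare the transmitted tail with that of the outgoing kink $\tilde A$. Define
\[
\Po = Q(\partial) - V''(B(q)), \qquad \mathcal C = \{(a,b) : e^{-\theta}a < -b < e^\theta a\}.
\]

\begin{lemma} \label{L:weights}
\textup{(i)} If $\xi, \xi' \in \mathcal C$, $u \in \X(\xi)$, and $\Po u \in \X(\xi')$, then $u \in \X(\xi')$.

\textup{(ii)} Suppose $m_- = m_R = 1$ and $a, a' > 1$. Then $\Po$ is a bijection of $\X(a,0)$. If $u \in \X(a,0)$ and $\Po u \in \X(a',0)$, then $u \in \X(a',0)$.
\end{lemma}

\begin{proof}
Let $\sigma = (cq - p)/s$ be time in the rest frame of $B$. In the coordinates $(\sigma,q)$, we have $\Po = -(\partial_\sigma^2 + L_B)$ and $e^{-ap-bq} = e^{sa\sigma - (ca+b)q}$. The cone $\mathcal C$ is given by $|ca+b| < sa$.

The wave propagators of $L_B \geq 0$ have speed one and grow at most linearly on $L^2$. So in (i), the contribution of data in the remote past tends to zero, and
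\[
u(\sigma) = -\int_0^\infty \frac{\sin(y\sqrt{L_B})}{\sqrt{L_B}}\,(\Po u)(\sigma - y)\,dy.
\]
This bounds $u$ and its $\sigma$-derivatives, locally in $L^2_q$, by the weight for $\xi'$. The equation then bounds the remaining derivatives.

In (ii), $W = V''(B) - 1$ is integrable. The operator $\partial_q^2 - \partial_\sigma^2 - 1$ has the nonnegative fundamental solution $E = \frac12 I_0(\sqrt{q^2-\sigma^2})\,1_{\{q < -|\sigma|\}}$, and for $q<0$,
\[
\int E(\sigma,q)\,e^{-sa\sigma + caq}\,d\sigma = \frac{\sinh(k|q|)}{k}\,e^{-ca|q|}, \qquad k = \sqrt{1+s^2a^2} < ca.
\]
The right-hand side is bounded and integrable. Thus on $\X(a,0)$, the equation $\Po u = f$ is equivalent to the Volterra equation $u = E*(Wu+f)$. Its Neumann series converges and does not depend on $a$.
\end{proof}

We write $r = \phi - A(p) - B(q)$ and denote the interaction of the incoming kinks by
\[
I(p,q) = V'(A+B) - V'(A) - V'(B) = \bO(AB).
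\]

\begin{lemma} \label{L:in}
Let $m = m_-$ and $1 < \lambda < \min\{2, e^\theta\}$. Then
\[
r \in \X(m,-m) \qquad\text{and}\qquad (\partial_p + m)r \in \X(\lambda m, -m).
\]
The limit $\varphi_1(q) = \lim_{p\to\infty} e^{mp}(\phi - B)$ satisfies $\Po(e^{-mp}\varphi_1) = 0$ and $\varphi_1(-\infty) = \tail(A)$. Moreover, for some $T > 0$,
\[
\varphi_1(q) \sim T\,\tail(A)\,e^{-\mu q} \text{ as } q \to +\infty, \quad\text{where } \mu = \sqrt{m_R^2 + s^2m^2} - cm.
\]
\end{lemma}

\begin{proof}
We have $\Po r = I + \bO(Ar) + \bO(r^2)$. Consider the statement
\[
H(\rho): \quad r \in \X(a,-b) \text{ whenever } (a,-b) \in \mathcal C \text{ and } a, b \leq \rho.
\]
By Proposition~\ref{P:exp}, $r$ and its derivatives are $O(e^{-\delta\max\{p,0\} + \delta\min\{q,0\}})$, so $H(\delta)$ holds.

Assume $H(\rho)$ with $\rho<m$, and let $\rho' = \min\{\lambda\rho, m\}$. Take $(a,-b) \in \mathcal C$ with $a,b \leq \rho'$. Then $I$ and $r^2$ belong to $\X(a,-b)$. If $b \leq \rho < a$, so does $Ar$, because $r \in \X(\rho,-b)$ and $A \in \X(a-\rho,0)$. Lemma~\ref{L:weights} then gives $r \in \X(a,-b)$. If $b > \rho$, we now know that $r \in \X(a,-\rho)$, whence $Br \in \X(a,-b)$. The reflected argument, with $V''(A)$ in place of $V''(B)$, again gives $r \in \X(a,-b)$. Thus $H(\rho')$ holds, and finitely many steps yield $H(m)$.

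It follows that $Ar, r^2 \in \X(\lambda m,-m)$. As $I = A\,(V''(B) - m^2) + \bO(A^2B)$, also $(\partial_p + m)I \in \X(\lambda m,-m)$. Since $\partial_p$ commutes with $\Po$, Lemma~\ref{L:weights} gives the claim for $(\partial_p+m)r$. Hence $e^{mp}(\phi - B)$ converges locally uniformly with all derivatives, $\varphi_1 = \tail(A) + O(e^{mq})$ on $\R$, and $\Po(e^{-mp}\varphi_1) = 0$.

The last equation says that $f = e^{-cmq}\varphi_1$ solves $(L_B + s^2m^2)f = 0$. As $c > 1$, this solution decays at $+\infty$, so it is asymptotic to a nonzero multiple of $e^{-(\mu+cm)q}$. It cannot vanish at a point $q_0$, for then $f1_{[q_0,\infty)}$ would contradict $L_B \geq 0$. Therefore $T > 0$.
\end{proof}

\begin{proposition}[Matching of tails] \label{P:match}
In any elastic collision, one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $m_- = m_+ = m_R$ and $\tail(\tilde A) = \varphi_1(+\infty) = T\,\tail(A)$;
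\item $Q(m_-, m_+) \leq m_R^2$.
\end{enumerate}
In case \textup{(a)}, the kinks $A$ and $\tilde A$ are both increasing or both decreasing.
\end{proposition}

To carry information across the region to the right of the kinks, we use a division lemma in the tradition of Ehrenpreis, Malgrange, and Tr\`eves \cite{Tre}. Its proof follows that of the proposition.

\begin{lemma} \label{L:div}
Let $m, a, b > 0$ and $\Omega = (-\infty,a)\times(-\infty,b)$. Suppose that $d \in \X(\xi)$ for all $\xi$ near $0$ and that $(Q(\partial) - m^2)d \in \X(\xi)$ for all $\xi \in \Omega$. Then $d \in \X(\xi)$ for all $\xi \in \Omega$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:match}]
Let $A_R = \tilde A(p) - \omega_R$ and $B_R = B(q) - \omega_R$. Fix a smooth $\chi$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Define
\[
d = \chi(p)\chi(q)\,(\phi - \omega_R - A_R - B_R) = \chi(p)\chi(q)\,(r + A - A_R)
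\]
and $\xi_0 = (a_0,b_0) = (\min\{m_-,m_R\}, \min\{m_+,m_R\})$. For functions supported in the first quadrant, membership in $\X(\xi)$ persists when either entry of $\xi$ is lowered. By Proposition~\ref{P:exp}, Lemma~\ref{L:in}, and time reversal,
\begin{equation} \label{d-start}
d \in \X(\delta\xi_0) \cap \X(a_0,-m_-) \cap \X(-m_+,b_0).
\end{equation}
Moreover,
\[
(Q(\partial) - m_R^2)d = \bO(A_Rd) + \bO(B_Rd) + \bO(d^2) + f \quad\text{with } f \in \X(\xi_0).
\]
Here $f$ consists of a term $\chi(p)\chi(q)\bO(A_RB_R)$ and of terms supported in the two half-strips where the cutoff varies. The latter are controlled by Lemma~\ref{L:in} and its time reversal.

Suppose $d \in \X(\rho\xi_0)$ with $0 < \rho < 1$, and fix a small $\eta > 0$ depending only on the masses. By \eqref{d-start} and convexity, $d \in \X((1-\eta)\rho\xi_0 + \eta(a_0,-m_-))$. Since $B_R \in \X(0,m_R)$, this gives $B_Rd \in \X([\rho + \eta(1-\rho)]\xi_0)$. The same holds for $A_Rd$. By Lemma~\ref{L:div}, $d \in \X(\rho'\xi_0)$ for every $\rho' < \min\{2\rho, \rho + \eta(1-\rho)\}$. Iterating, we find that $d \in \X(\rho\xi_0)$ for all $\rho < 1$.

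Lemma~\ref{L:in} also shows that $(\partial_p + a_0)d \in \X(a_0+\delta, -m_-)$. By convexity again, for each $b < b_0$ there is an $a > a_0$ with
\begin{equation} \label{d-end}
(\partial_p + a_0)d \in \X(a,b).
\end{equation}
Integrating in $p$, we obtain for $q \geq 1$ and every $b < b_0$ that
\[
1_{\{m_- \leq m_R\}}\,\varphi_1(q) - 1_{\{m_R \leq m_-\}}\,\tail(\tilde A) = \lim_{p\to\infty} e^{a_0p}d = O(e^{-bq}).
\]
As $\tail(\tilde A) \neq 0$, this excludes $m_R < m_-$. By time reversal $m_+ \leq m_R$ as well, so $b_0 = m_+$. If the three masses agree, we obtain (a). Otherwise we may assume $m_- < m_R$, and then $\mu \geq m_+$. Since $Q(m_-,\mu) = m_R^2$, this is (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:div}]
Let $f = (Q(\partial) - m^2)d$. Its transform $\hat f(\alpha,\beta) = \iint e^{\alpha p + \beta q}f$ is holomorphic on $\Omega + i\R^2$ and decays rapidly in the imaginary directions. Near $i\R^2$ it equals $(Q - m^2)\hat d$.

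The smooth conic $Q = m^2$ is parametrized by
\[
\zeta \mapsto \tfrac ms\bigl(\sinh(\tfrac\theta2 + \zeta), \sinh(\tfrac\theta2 - \zeta)\bigr), \qquad \zeta \in \mathbb C.
\]
The real part of this point is $\cos(\Im\zeta)$ times a vector depending only on $\Re\zeta$. Moving $\Im\zeta$ to the nearest zero of the cosine therefore joins any point of the conic in $\Omega + i\R^2$ to $i\R^2$, without leaving that tube. By analytic continuation, $\hat f$ vanishes on the conic throughout the tube. So $\hat f/(Q - m^2)$ is a holomorphic extension of $\hat d$.

Since $Q - m^2$ is a monic quadratic in $\alpha$, its modulus is $\gtrsim \eta^2$ on some circle of radius between $\eta$ and $2\eta$ about any given $\alpha$. By the maximum principle, the extension also decays rapidly. We conclude by shifting the contour in the inversion formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mass}]
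We have $Q(m_-,m_+) \geq (2+2c)m_R^2/\Lambda^2 = 4\gamma^2m_R^2/\Lambda^2 > m_R^2$. So case (a) holds, and by reflection $m_L = m_\pm$ too. In the $\phi^6$ model, $m_{\pm1} = 2m_0$. Thus $\Lambda \leq 2$, while adjacent vacua never have equal masses.
\end{proof}

For the rest of the paper we consider collisions whose four masses agree, and we rescale $(t,x)$ so that they equal $1$. We call such collisions \emph{balanced}. They fall under case (a), as do their reflections. Set $W = V''(B) - 1$ and
\[
\Po_n = \partial_q^2 - 2nc\,\partial_q + n^2 - 1 - W, \quad\text{so that}\quad \Po(e^{-np}\varphi) = e^{-np}\Po_n\varphi.
\]
Let $f_\pm(q,\kappa)$ denote the Jost solutions of $f'' = (\kappa^2 + W)f$, with $f_\pm \sim e^{\mp\kappa q}$ as $q \to \pm\infty$. As $L_B \geq 0$, they are positive and comparable to $e^{\mp\kappa q}$ on all of $\R$ when $\kappa > 1$.

For \emph{every} $c > 1$, whether or not it comes from an elastic collision, let $\varphi_n = \varphi_n(q;c)$ be the unique bounded solutions of
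\begin{equation} \label{hierarchy}
\Po_1\varphi_1 = 0, \quad \varphi_1(-\infty) = \tail(A), \qquad \Po_n\varphi_n = G_n \quad (n \geq 2).
\end{equation}
Here $G_n$ is the coefficient of $X^n$ in the Taylor series of $V'(B + \sum_{k=1}^{n-1}\varphi_kX^k)$. The function $\varphi_1$ is a multiple of $e^{cq}f_+(q,c)$, and the others are supplied by Lemma~\ref{L:weights}(ii). In general these functions contain noninteger powers of $e^q$ as $q \to -\infty$. Elasticity forbids this.

\begin{proposition}[Integer exponents] \label{P:int}
If $c$ comes from a balanced elastic collision with incoming kinks $A$ and $B$, then each $\varphi_n(\,\cdot\,;c)$ has an asymptotic expansion in nonnegative integer powers of $e^q$ as $q \to -\infty$. This expansion may be differentiated.
\end{proposition}

\begin{proof}
Let $\varphi_0 = B$ and $R_N = \phi - \sum_{n<N}\varphi_n e^{-np}$. Then $R_2 \in \X(a,0)$ for some $a \in (1,2]$. Indeed, the required bounds are trivial for $p \leq 1$. For $p \geq 1$ they follow from Lemma~\ref{L:in} if $q \leq 1$, and from \eqref{d-end} with $b=0$ if $q \geq 1$.

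Suppose $R_N \in \X(a,0)$ with $N \geq 2$ and $N - 1 < a \leq N$. Expanding $\Po(\phi - B) = V'(\phi) - V'(B) - V''(B)(\phi - B)$ gives
\[
\Po R_N - G_Ne^{-Np} \in \X(a+1,0) \cap \X(N,0).
\]
By Lemma~\ref{L:weights}(ii), we may take $a = N$. A second application of that lemma gives $R_{N+1} \in \X(N+1,0)$. Hence $R_N \in \X(N,0)$ for all $N \geq 2$.

Let $D_M = \prod_{k=0}^{M-1}(\partial_q - k)$. The reflected expansion shows that $D_M\phi = O(e^{Mq})$ uniformly in $p$. Therefore
\[
\sum_{n<N} D_M\varphi_n(q)\,e^{-np} = O(e^{Mq} + e^{-Np}).
\]
Evaluate this at $p = k - Mq/N$ for $0 \leq k < N$ and invert the Vandermonde matrix. The result is $D_M\varphi_n = O(e^{M(1-n/N)q})$, which for large $N$ is $O(e^{(M-1/2)q})$ as $q \to -\infty$. Integrating this differential equation gives the expansion to order $M-1$.
\end{proof}

\section{Fast collisions and a convolution equation} \label{S:conv}

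We now let $v \to 1$. Multiplying $\phi$ by a constant, which leaves the masses unchanged, we arrange that $\omega_R = 2\pi$.

\begin{proposition}[The convolution equation] \label{P:conv}
Suppose there are balanced elastic collisions $\phi_j$, all with the same four vacua, whose speeds tend to $1$. Then $V$ agrees on $[\omega_* - 2\pi, \omega_* + 2\pi]$ with a smooth $2\pi$-periodic function $U$. Moreover, for some constant $q_*$ and all $y \in \R$,
\begin{equation} \label{conv}
\int_0^{2\pi} \bigl[U'(y+z) - U'(y)\bigr]w(z)\,dz = q_*U'(y), \quad\text{where } w = \frac1{\sqrt{2U}}.
\end{equation}
\end{proposition}

After spacetime translations, the incoming kinks $A$ and $B$ do not depend on $j$. The small parameter is $\epsilon_j = 1/(2s_j)$, and the proposition rests on the following lemma, which we prove afterwards.

\begin{lemma}[Born approximation] \label{L:born}
Locally uniformly in $(p,q)$,
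\[
\frac{\phi_j - \Phi^-}{\epsilon_j} \to h(p,q) = -\int_p^\infty\!\int_{-\infty}^q I(p',q')\,dq'\,dp'.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:conv}]
The equation $\Po_1\varphi_1 = 0$ gives
\begin{equation} \label{phi1}
\varphi_1'(q) = -\int_q^\infty e^{2c(q-y)}W(y)\varphi_1(y)\,dy.
\end{equation}
Hence $\|\varphi_1'\|_1 \les \|\varphi_1\|_\infty/c$, and so $T = 1 + O(\epsilon_j)$. By Proposition~\ref{P:match} and its reflection, the outgoing kinks are $\tilde A(p - p_j)$ and $\tilde B(q - q_j)$, with $\tilde A, \tilde B$ fixed and $p_j, q_j = O(\epsilon_j)$. Along a subsequence, $(p_j,q_j)/\epsilon_j \to (p_*,q_*)$.

Let $\tilde I = V'(\tilde A + \tilde B - \omega_+) - V'(\tilde A) - V'(\tilde B)$. Reversing time in Lemma~\ref{L:born}, we find
\begin{equation} \label{two-born}
\frac{\Phi_j^+ - \Phi^-}{\epsilon_j} \to h(p,q) + \int_{-\infty}^p\int_q^\infty \tilde I(p',q')\,dq'\,dp'.
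\end{equation}
In particular, $\tilde A(p) + \tilde B(q) - \omega_+ = A(p) + B(q)$. Therefore
\[
\tilde A = A + \omega_R, \qquad \tilde B = B + \omega_L, \qquad \omega_+ = \omega_L + \omega_R.
\]
If $\omega_L \neq \omega_R$, then $\omega_+$ is a vacuum strictly between them, so $\omega_+ = 0$. In either case $\omega_L = \pm2\pi$. Next, $2V(A + 2\pi) = (\tilde A')^2 = 2V(A)$, which is the asserted periodicity. Similarly $\tilde I = I$.

The left-hand side of \eqref{two-born} converges to $-p_*A'(p) - q_*B'(q)$. Differentiating the resulting identity in $q$ gives
\[
\int_\R I(p,q)\,dp = q_*B''(q) = q_*U'(B(q)).
\]
Now use $\int V'(A)\,dp = \int A''\,dp = 0$, and substitute $y = B(q)$ and $z = A(p)$. Since $|dp| = w(z)\,|dz|$, periodicity yields \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:born}]
We have $|I| \les e^{q-p}$ uniformly in $j$. By Lemma~\ref{L:in}, $r_j = \phi_j - \Phi^-$ lies in $\X(1,-1)$, with bounds that may depend on $j$. As $q - p = 2\gamma vt$, we may apply d'Alembert's formula from $t = -\infty$:
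\[
r_j(p,q) = -\epsilon_j\iint_{\Gamma_j} \bigl[I + V'(\Phi^- + r_j) - V'(\Phi^-)\bigr](p+y, q-z)\,dy\,dz.
\]
Here $\Gamma_j = \{y > -e^{-\theta_j}z,\ z > -e^{-\theta_j}y\}$ is the backward light cone. These cones shrink to the first quadrant, and they lie in a fixed cone on which $e^{-y-z}$ is integrable.

Let $S_j(\rho) = \sup_{q-p\leq\rho} e^{p-q}|r_j|$, which is finite. So long as $|r_j| \leq 1$ on this half-plane, we have $S_j(\rho) \les \epsilon_j(1 + S_j(\rho))$ uniformly in $j$ and $\rho$. By continuity in time, $S_j(\rho) \les \epsilon_j$ for each fixed $\rho$ and all large $j$. The lemma follows by dominated convergence.
\end{proof}

\section{Deconvolution and rigidity of the potential} \label{S:deconv}

Two further facts are needed, both of which concern only the ordinary differential equations \eqref{hierarchy}.

\begin{proposition}[Speeds bounded away from $1$] \label{P:bounded}
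Suppose there are balanced elastic collisions, all with the same four vacua, for a bounded infinite set of values of $c$. Then \textup{(iii)} of Theorem~\ref{T:main} holds.
\end{proposition}

\begin{proposition}[Trigonometric polynomials] \label{P:trig}
Let $V$ be an admissible $2\pi$-periodic trigonometric polynomial whose vacua are $2\pi\mathbb Z$ and have mass $1$. Let $A$ and $B$ be kinks with $A(+\infty) = B(-\infty) = 0$ and $B(+\infty) = 2\pi$. If the conclusion of Proposition~\ref{P:int} holds along a sequence $c_j \to \infty$, then $V(\phi) = 1 - \cos\phi$.
\end{proposition}

Granting these for the moment, we prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Assume (i). By Theorem~\ref{T:mass}, the collisions are balanced after rescaling. Infinitely many of them share the same $\omega_+$. In view of Proposition~\ref{P:bounded}, we may suppose that their speeds tend to $1$, so that Proposition~\ref{P:conv} applies.

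Taking Fourier coefficients in \eqref{conv}, we get
\[
\bigl[\hat w(n) - q_*\bigr]\,n\,\hat U(n) = 0, \quad\text{where } \hat w(n) = \int_0^{2\pi}(e^{inz} - 1)w(z)\,dz.
\]
For each $\eta > 0$, the Riemann--Lebesgue lemma gives
\[
\liminf_{|n|\to\infty}\,\bigl[-\Re\hat w(n)\bigr] \geq \int_\eta^{2\pi-\eta} w(z)\,dz.
\]
As $w(z) \sim 1/z$ near $0$, it follows that $\Re\hat w(n) \to -\infty$. Thus $\hat w(n) - q_*$ has only finitely many zeros, and $U$ is a trigonometric polynomial. The equations \eqref{hierarchy} are the same for $U$ as for $V$. Propositions~\ref{P:int} and~\ref{P:trig} now show that $U(\phi) = 1 - \cos\phi$.
\end{proof}

The remaining proofs use the classical theory of reflectionless potentials \cite{KM, GGKM, DT}. If a Schwartz potential $W$ has vanishing reflection coefficient, then
\begin{equation} \label{trace}
W = -4\sum_i \kappa_i\psi_i^2,
\end{equation}
where $-\kappa_i^2$ are the eigenvalues of $-\partial^2 + W$, with $\kappa_i>0$, and $\psi_i$ are the normalized eigenfunctions.

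\begin{proof}[Proof of Proposition~\ref{P:bounded}]
Since $W = O(e^{-|q|})$, the solution $f_+$ is holomorphic for $\Re\kappa > -\frac12$. At $-\infty$ we have an expansion $W \sim \sum_{k\geq1}W_ke^{kq}$. Consequently $f_-$ extends meromorphically to $\mathbb C$, with poles only where $-2\kappa$ is a positive integer, and
\[
f_-(q,\kappa) \sim e^{\kappa q}\sum_{k\geq0}y_ke^{kq}, \qquad y_0 = 1, \qquad k(k+2\kappa)y_k = \sum_{i=1}^k W_iy_{k-i}.
\]
To see this, truncate the series at an order greater than $2|\kappa|$ and solve the Volterra equation from $-\infty$ for the remainder.

The Wronskian of $f_+(\,\cdot\,,\kappa)$ and $f_-(\,\cdot\,,-\kappa)$ is thus meromorphic for $\Re\kappa > -\frac12$. Let $\kappa = c$ be one of the given values, with $2c \notin \mathbb Z$. By Proposition~\ref{P:int} with $n=1$, the Wronskian has an expansion in the functions $e^{(k-2c)q}$, $k \geq 0$. Being constant in $q$, it must vanish. These zeros accumulate, so the Wronskian vanishes identically. For imaginary $\kappa$, this says that $W$ is reflectionless. By symmetry, so is $V''(K) - 1$ for each of the four kinks $K$.

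Two of these kinks lie on opposite sides of $\omega_*$. They are $A$ and $B$ if $\omega_L \neq \omega_R$, and otherwise $\tilde A$ and $B$, by the last assertion of Proposition~\ref{P:match}. By \eqref{trace}, $V'' \leq 1$ on both sides of $\omega_*$, and so $V'''(\omega_*) = 0$.

For either of the two kinks, it follows that $V''(K(y)) - 1 = O(e^{-2|y|})$ at the end approaching $\omega_*$. Then \eqref{trace} forces $\kappa_i \geq 1$, whereas $L_K \geq 0$ forces $\kappa_i \leq 1$. There is therefore a single eigenfunction $\psi$. It is proportional to $K'$ and solves $\psi'' = \psi - 4\psi^3$. Hence $K' = \pm\frac2\nu\sech(y - y_0)$ for some $\nu > 0$, which gives $V(\phi) = \nu^{-2}[1 - \cos\nu(\phi - \omega_*)]$ on the range of $K$. Finally, $\nu^2 = -V^{(4)}(\omega_*)$ is the same for both kinks.
\end{proof}

In Proposition~\ref{P:trig}, the values $c_j$ accumulate only at infinity and may be very sparse. There we replace analytic continuation by Borel summation. For $n \geq 2$, write
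\[
\Po_n = (\partial_q - \lambda_-)(\partial_q - \lambda_+) - W, \qquad \lambda_\pm = nc \pm \sqrt{1 + n^2s^2}.
\]
Note that $\lambda_+\lambda_- = n^2 - 1$. As $c$ increases from $n/2$ to $\infty$, the root $\lambda_-$ decreases from $1$ to $0$. It is analytic in $1/c$ near $c = \infty$.

\begin{lemma} \label{L:borel}
Under the hypotheses of Proposition~\ref{P:trig}, for each $n$ and all sufficiently large $c$, the function $\varphi_n(q;c)$ equals a constant plus $O(e^{q/2})$ as $q \to -\infty$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:trig}]
With $X = e^{-p}$, write $A = \sum_{k\geq1}\alpha_kX^k$ and $V''(A) - 1 = \sum_{k\geq1}Z_kX^k$. Let $\beta_0 = \lim_{q\to-\infty}e^{-q}B(q) \neq 0$. We claim that for $n \geq 1$,
\begin{equation} \label{corner}
\varphi_n = \alpha_n + \beta_n(c)e^q + O(e^{2q}) \quad\text{as } q \to -\infty,
\end{equation}
locally uniformly for $c$ in a complex neighbourhood of the half-line $c > \max\{1, n/2\}$, where
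\begin{equation} \label{recursion}
n(n-2c)\beta_n(c) = h_n(c), \qquad h_n(c) = \sum_{k=1}^n Z_k\beta_{n-k}(c).
\end{equation}
Note that each $\varphi_n \in L^\infty$ is holomorphic in $c$ near $(1,\infty)$, since it is obtained from a Volterra series.

For $n = 1$, the claim follows by using \eqref{phi1} twice. Let $n \geq 2$ and assume it for smaller indices. The equation $A'' = V'(A)$ shows that $G_n(-\infty) = (n^2-1)\alpha_n$. Thus $H = W\varphi_n + G_n - (n^2-1)\alpha_n$ is bounded and $O(e^q)$, and
\begin{equation} \label{green}
\varphi_n(q) - \alpha_n = \int_q^\infty \frac{e^{\lambda_-(q-y)} - e^{\lambda_+(q-y)}}{\lambda_+ - \lambda_-}\,H(y)\,dy.
\end{equation}
For $c > n/2$ we have $0 < \lambda_- < 1$ and $\lambda_+ > 3$. So \eqref{green} equals
\[
\frac{\Gamma(c)\,e^{\lambda_-q}}{\lambda_+ - \lambda_-} + O(e^q), \quad\text{where } \Gamma(c) = \int_\R e^{-\lambda_-y}H(y)\,dy.
\]
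The function $\Gamma$ is holomorphic near $(n/2,\infty)$. By Lemma~\ref{L:borel} it vanishes for large $c$, hence identically. Therefore $\varphi_n - \alpha_n = O(e^q)$. Now $W\varphi_n + G_n$ is the coefficient of $X^n$ in $V'(\phi) - \phi$ for the formal series $\phi = B + \sum\varphi_kX^k$. It follows that $H = h_ne^q + O(e^{2q})$. Returning to \eqref{green}, we obtain \eqref{corner} and \eqref{recursion}.

Next let $n \geq 3$ and let $c$ decrease to $n/2$, so that $\lambda_- \to 1$. The expansions for smaller indices are uniform in this limit. By \eqref{green}, $\varphi_n - \alpha_n = O(e^{q/2})$ uniformly, whence $H = h_ne^q + O(e^{3q/2})$ uniformly. Thus $0 = \Gamma(c) = h_n(c)/(1 - \lambda_-) + O(1)$, and we conclude that
\begin{equation} \label{null}
h_n(n/2) = 0 \quad\text{for all } n \geq 3.
\end{equation}
By \eqref{recursion}, this condition expresses $Z_n$ in terms of $Z_1,\dots,Z_{n-1}$. So the whole series is determined by $Z_1$ and $Z_2$. (Physicists know such conditions as the vanishing of threshold amplitudes; see \cite{Vol} for the link with reflectionless potentials.)

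We can exhibit all solutions of \eqref{null}. For $b_1, b_2 \in \R$, let
\[
\tau = 1 + b_1X + b_2X^2 + \tfrac19b_1b_2X^3, \qquad Z = -2(X\partial_X)^2\log\tau.
\]
Let $\tau_\kappa$ be obtained from $\tau$ by multiplying $b_1$ by $\frac{2\kappa-1}{2\kappa+1}$ and $b_2$ by $\frac{\kappa-1}{\kappa+1}$. Then $f = X^\kappa\tau_\kappa/\tau$ solves $(X\partial_X)^2f = (\kappa^2 + Z)f$. This is the Kay--Moses formula \cite{KM} for the eigenvalues $-\frac14$ and $-1$, and it is an algebraic identity in $b_1$, $b_2$, $\kappa$.

When $\kappa = -n/2$ with $n \geq 3$, the polynomial $\tau_\kappa$ is well defined. The Taylor coefficients of $\beta_0\tau_\kappa/\tau$ then satisfy \eqref{recursion} for the potential $Z$ at $c = n/2$, including at the index $n$. Hence the coefficients of $Z$ obey \eqref{null}. The first two are $-2b_1$ and $4b_1^2 - 8b_2$, and these can be prescribed freely. Therefore $V''(A) - 1 = Z$ near $X = 0$ for suitable $b_1, b_2$.

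Replacing $X$ by $-X$ in the series for $A$ gives the kink on the other side of the vacuum $0$. So $A$ extends to a real-analytic function of $X \in \R$. Consequently $Z$ has no real poles, and $\tau$ has no real zeros. If $b_1 \neq 0$, then $\tau$ has odd degree; thus $b_1 = 0$ and $b_2 \geq 0$. As $V''$ is not constant, $b_2 > 0$. This means that $V''(A(p)) = 1 - 2\sech^2(p - p_0)$. So $A'$ is a multiple of $\sech(p - p_0)$, and $V(\phi) = 1 - \cos\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:borel}]
Put $z = 2c$. As $V$ is analytic, $B$ extends holomorphically to a strip $|\Im q| < \rho$, on which $B'$, $B''$, and $W$ are $O(e^{-|\Re q|})$. For functions holomorphic on
\[
D = \bigl\{(q,y) \in \mathbb C^2 : |\Im q| + \operatorname{dist}(y,[0,\infty)) < \rho\bigr\},
\]
define $\|\check g\|_R = \sup_D |\check g|\,e^{|\Re q|/2 - R|y|}$. Let $\mathcal L_0$ consist of the functions given, for real $q$ and large $z$, by
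\[
g(q,z) = z^N\int_0^\infty e^{-zy}\,\check g(q,y)\,dy
\]
with some integer $N \geq 0$ and with $\|\check g\|_R < \infty$ for some $R$. Define $\mathcal S$ in the same way, but with $\check g$ independent of $q$ and without the weight in $q$.

Products correspond to convolutions in $y$, and division by $z$ to integration from $0$, which has norm at most $1/R$. Therefore $\mathcal L = \mathcal S + \mathcal SB + \mathcal L_0$ is an algebra containing every $V^{(k)}(B)$. An element of $\mathcal S$ that vanishes along a sequence $z_j \to \infty$ vanishes identically. Otherwise the first nonzero Taylor coefficient of $\check g$ at $0$ would make it asymptotic to a nonzero multiple of a power of $z$. We will show by induction that $\varphi_n \in \mathcal L$, which implies the lemma.

We need two operators. The first is $\mathcal R = (nz - \partial_q)^{-1}$, which acts by
\[
\check g \mapsto \frac1n\int_0^y \check g\Bigl(q + \frac{y - y'}{n}, y'\Bigr)\,dy'.
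\]
The argument stays in $D$ along the segment of integration, and the norm of $\mathcal R$ is at most $(R - \frac12)^{-1}$. For the second, take $\lambda$ small and set
\[
\ell_\lambda g = \frac{\int e^{-\lambda q}g\,dq}{\int e^{-\lambda q}B'\,dq}, \qquad \mathcal T_\lambda g(q) = \int_{-\infty}^q e^{\lambda(q-q')}\bigl[g - (\ell_\lambda g)B'\bigr](q')\,dq',
\]
integrating horizontally. The last integral may equally be started from $+\infty$. So $\mathcal T_\lambda$ is bounded on holomorphic functions of size $e^{-|\Re q|/2}$, uniformly over the strips $|\Im q| < \rho' \leq \rho$, and it depends holomorphically on $\lambda$. With $\lambda = \lambda_-$, both $\mathcal T_\lambda$ and $\ell_\lambda$ are convergent power series in $1/z$. Hence $\mathcal T_{\lambda_-}$ is bounded for $\|\cdot\|_R$, uniformly in large $R$, and $\ell_{\lambda_-}$ maps $\mathcal L_0$ into $\mathcal S$.

For $n = 1$, the equation $u = -\mathcal R[W(\tail(A) + \int_{-\infty}^q u)]$ has a solution $u \in \mathcal L_0$, by contraction for large $R$. Then $\tail(A) + \int_{-\infty}^q u$ is a bounded solution of \eqref{hierarchy}. So $\varphi_1 = \tail(A) + (\ell_0u)B + \mathcal T_0u \in \mathcal L$.

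Now let $n \geq 2$. By induction $G_n \in \mathcal L$. Dividing its component in $\mathcal S + \mathcal SB$ by $n^2 - 1$, we obtain $\varphi^\flat \in \mathcal S + \mathcal SB$ with $F = G_n - \Po_n\varphi^\flat \in \mathcal L_0$. By contraction, there is a $u \in \mathcal L_0$ with
\[
u = \mathcal R\bigl[\lambda_-u - \mathcal T_{\lambda_-}(Wu + F)\bigr].
\]
Since $\lambda_+ = nz - \lambda_-$, this says that $(\partial_q - \lambda_+)u = \mathcal T_{\lambda_-}(Wu+F)$. Hence $\Po_nu = F - MB'$, where $M = \ell_{\lambda_-}(Wu+F) \in \mathcal S$. The bounded function $d = \varphi_n - \varphi^\flat - u$ therefore solves
\[
\Po_nd = M(z)B'.
\]

Take $z = 2c_j$ with $j$ so large that $\lambda_- < \frac12$. By hypothesis, $d$ is a constant plus $O(e^{q/2})$ at $-\infty$. The equation forces this constant to vanish, because $n^2 \neq 1$. The function $e^{-ncq}f_-(q,\sqrt{1+n^2s^2})$ is annihilated by the adjoint of $\Po_n$, is positive, and is comparable to $e^{-\lambda_-q}$. Integrating the equation against it produces no boundary terms. As $B' > 0$, we find that $M(2c_j) = 0$.

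It follows that $M \equiv 0$. By uniqueness of bounded solutions, $d = 0$ for all large $z$, and so $\varphi_n \in \mathcal L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALY} M. A. Amin, E. A. Lim, and I-S. Yang, \emph{A clash of kinks: phase shifts in colliding non-integrable solitons}, arXiv:1308.0605; \emph{A scattering theory of ultrarelativistic solitons}, arXiv:1308.0606.

\bibitem{BMW} B. Birnir, H. P. McKean, and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994).

\bibitem{CJ} G. Chen and J. Jendrej, \emph{Kink networks for scalar fields in dimension $1+1$}, arXiv:2109.14342.

\bibitem{CJ2} G. Chen and J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein--Gordon equations}, arXiv:2301.10279.

\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).

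\bibitem{Den} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993).

\bibitem{GGKM} C. S. Gardner, J. M. Greene, M. D. Kruskal, and R. M. Miura, \emph{Korteweg--de Vries equation and generalizations. VI}, Comm. Pure Appl. Math. 27 (1974).

\bibitem{HKV} N. Hu, R. Killip, and M. Vi\c{s}an, \emph{Deconvolutional determination of the nonlinearity in a semilinear wave equation}, arXiv preprint, July 2023.

\bibitem{JKL} J. Jendrej, M. Kowalczyk, and A. Lawrie, \emph{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J. 171 (2022), arXiv:1911.02064.

\bibitem{KM} I. Kay and H. E. Moses, \emph{Reflectionless transmission through dielectrics and scattering potentials}, J. Appl. Phys. 27 (1956).

\bibitem{Kic} S. Kichenassamy, \emph{Breather solutions of the nonlinear wave equation}, Comm. Pure Appl. Math. 44 (1991).

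\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, \emph{The scattering map determines the nonlinearity}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem{MM11} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011).

\bibitem{MM15} Y. Martel and F. Merle, \emph{On the nonexistence of pure multi-solitons for the quartic gKdV equation}, Int. Math. Res. Not. (2015).

\bibitem{MM16} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{MM18} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).

\bibitem{Mou} A. Moutinho, \emph{On the kink-kink collision problem for the $\phi^6$ model with low speed}, arXiv:2211.09749.

\bibitem{Mun} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010).

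\bibitem{PS} J. K. Perring and T. H. R. Skyrme, \emph{A model unified field equation}, Nuclear Phys. 31 (1962).

\bibitem{Tre} F. Tr\`eves, \emph{Differential polynomials and decay at infinity}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem{Vol} M. B. Voloshin, \emph{Zeros of tree-level amplitudes at multiboson thresholds}, Phys. Rev. D 47 (1993).

\end{thebibliography}

\end{document}
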